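\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\demo{\noindent{\bf Proof. }}
\def\QED{\hfill$\square$\medskip}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\QQ}{\mathbb Q}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\CH}{CH}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}
\title{\bf Gorenstein links in singular rings \\ and their Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We classify the unmixed ideals of height $c\geq 3$ of an arbitrary Gorenstein local ring up to even Gorenstein linkage. The complete invariant is a truncated dualizing complex together with a class in a Grothendieck group. The linkage classes of Cohen--Macaulay ideals therefore form an abelian group. For quotients of regular rings we show that this group is, rationally, the sum of the Chow groups of codimensions $c+1, c+3,\ldots$. Finally, torsion cycles are used to produce perfect ideals that cannot be linked to a complete intersection, which answers a question of Somasundaram.
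\end{abstract}

\section{Introduction}
Let $(R,\m)$ be a Gorenstein local ring. Two proper ideals $I$ and $K$ of height $c$ are {\em directly linked} if there is an ideal $G\subset I\cap K$ of height $c$, with $R/G$ Gorenstein, such that
$$
K=G\colon I \qquad\mbox{and}\qquad I=G\colon K .
$$
Ideals joined by a chain of direct links lie in the same {\em linkage class}, and they are {\em evenly linked} if the chain has even length. The members of the class of a complete intersection are called {\em glicci}.

In the original theory of Peskine and Szpiro \cite{PS} the ideal $G$ is a complete intersection. Such links are very sensitive to the singularities of $R$. For example, Corso and Polini \cite{CP} proved that a link $I=J\colon\p$ of a prime satisfies $I^2=JI$ as soon as $R_\p$ is not regular. Gorenstein links \cite{Sch, KMMNP} are far more flexible, and the basic problem is to say what they preserve. The model for an answer is Rao's theorem \cite{Ra}.

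\medskip
\noindent{\bf Theorem A\ }{\em Two locally Cohen--Macaulay subschemes of ${\mathbb P}^n$ of pure codimension two are evenly linked if and only if the second syzygies of their coordinate rings are stably isomorphic up to a twist.}
\medskip

The questions this raises in higher codimension are surveyed in \cite[Section 8]{MN1}. Casanellas, Drozd and Hartshorne \cite{CDH} related Gorenstein links of codimension two to filtrations of maximal Cohen--Macaulay modules. Building on their method, Somasundaram \cite{So} recently obtained the following result.

\medskip
\noindent{\bf Theorem B\ }{\em If $\dim R\geq2$ and $R/\m$ is infinite, then every $\m$-primary ideal is glicci. In a polynomial ring over an infinite field, a homogeneous Cohen--Macaulay ideal is glicci if it is monomial or has dimension at most two.}
\medskip

He also found Cohen--Macaulay ideals of singular rings that are not glicci, and asked whether all {\em perfect} ideals of a Gorenstein ring are glicci \cite[Question 1.2]{So}.

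Our purpose is to determine exactly what a singular ring contributes. Two invariants of an ideal $I$ of height $c$ are involved. The first is classical \cite{Sch, N}. It is the complex
$$
D(R/I)=\tau_{>c}\RHom_R(R/I,R)
$$
in the derived category, and it vanishes if and only if $R/I$ is Cohen--Macaulay. For the second, let $K^c$ be the Grothendieck group of the modules of codimension at least $c$. Let $\Gamma$ be the subgroup generated by the Gorenstein rings $R/G$ of codimension $c$, and set
$$
L^c(R)=K^c/\Gamma .
$$

\noindent{\bf Theorem \ref{main}\ }{\em Let $R$ be a Gorenstein local ring and let $I$, $I'$ be unmixed ideals of height $c\geq3$. Then $I$ and $I'$ are evenly linked if and only if $D(R/I)\simeq D(R/I')$ and $[R/I]=[R/I']$ in $L^c(R)$.}
\medskip

It follows that $L^c(R)$ is the set of linkage classes of Cohen--Macaulay ideals of height $c$. The theorem is false for $c=2$.

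Section 2 turns filtrations of modules into chains of links. Section 3 constructs the filtrations, by means of canonical ideals, and completes the classification. In Section 4 we show that, when $R$ is a quotient of a regular local ring,
$$
L^c(R)_\QQ\simeq \CH^{c+1}(R)_\QQ\oplus\CH^{c+3}(R)_\QQ\oplus\CH^{c+5}(R)_\QQ\oplus\cdots .
$$
Perfect ideals have torsion classes. We show that these classes can be nonzero, so that Somasundaram's question has a negative answer in every height $c\geq3$. We work with local rings throughout and make no claim about homogeneous links.

For background we use \cite{BH} on canonical modules, \cite{Q} on Grothendieck groups, and \cite{F, Ro} on Chow groups.

\section{Links of ideals and filtrations of modules}
In this section we give a module--theoretic condition for two ideals to be evenly linked. We first treat two ideals that differ by one element, and then reduce the general case to this one.

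From now on $R$ is a Gorenstein local ring, $2\leq c\leq\dim R$, and modules are finitely generated unless they occur in an injective resolution. We write $\M^p$ for the category of modules of codimension at least $p$, and $K^p$ for its Grothendieck group. Let $\C$ consist of $0$ and the Cohen--Macaulay modules of codimension $c$. The members of $\C$ of finite projective dimension are the {\em perfect} ones. The functor
$$
M^\vee=\Ext^c_R(M,R)
$$
is left exact on $\M^c$ and is an exact duality on $\C$.

An inclusion $P\subset V$ in $\M^c$ is {\em admissible} if $V^\vee\to P^\vee$ is onto. This is automatic when $V/P\in\C$. A module is {\em G-filtered} if it has a finite filtration whose factors are Gorenstein rings $R/G$ of codimension $c$. It is {\em CI-filtered} if the ideals $G$ can be taken to be complete intersections. Such modules belong to $\C$.

We often use prime avoidance in the following form: if none of finitely many primes contains $\fa$, then every coset of $\fa$ has an element outside all of them. The first proposition is standard.

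\begin{Proposition}\label{double}
Two unmixed ideals $I$, $I'$ of height $c$ are evenly linked in each of the following cases:
\begin{itemize}
\item[{\rm (a)}] $I/G\simeq I'/G'$ for Gorenstein ideals $G\subsetneq I$ and $G'\subsetneq I'$ of height $c$;
\item[{\rm (b)}] $I/\fb\simeq I'/\fb$ for a complete intersection $\fb\subset I\cap I'$ of height $c-1$.
\end{itemize}
\end{Proposition}
\demo
In (a) both ideals are directly linked to $\Ann(I/G)$. In (b) the isomorphism is multiplication by a unit $u$ of the total ring of fractions of $R/\fb$. Take a regular element $b\in\m(I/\fb)$ and apply (a) to $(\fb,b)$ and $(\fb,ub)$. \QED

The next statement is an ideal--theoretic counterpart of the removal of a rank two layer in \cite{CDH} and \cite{So}.

\begin{Proposition}\label{step}
Let $I_1\subset I$ be unmixed ideals of height $c$. Suppose that $I/I_1\simeq R/G$, with $G$ Gorenstein of height $c$, and that $I/I_1\subset R/I_1$ is admissible. Then $I$ and $I_1$ are evenly linked.
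\end{Proposition}
\demo
Let $B$ be the quotient of $R$ by a regular sequence of length $c-1$ in $\m I_1$. We work in $B$ and keep the names of the ideals. Neither $I$ nor $I_1$ is principal, because each still needs at least $c$ generators. Write $I=I_1+(s)$ with $s$ regular, so that $G=I_1\colon s$.

For an ideal $\fa$ of height one we have $\fa^{-1}/B\simeq\Ext^1_B(B/\fa,B)\simeq(B/\fa)^\vee$. In these terms the dual of $B/G\stackrel{s}{\longrightarrow}B/I_1$ is
$$
I_1^{-1}/B\longrightarrow G^{-1}/B,\qquad u\mapsto su .
$$
This map is onto and its target is cyclic. Hence $G^{-1}=B+Bsu$ for some $u\in I_1^{-1}$. After adding an element of $B$ we may assume that $u$ is a unit of the total ring of fractions. Set $v=su$.

We have $vG\subset uI_1\subset B$, and $uI_1\neq B$ since $I_1$ is not principal. As a module $uI_1\simeq I_1$ satisfies $S_2$, so it is an unmixed ideal of height one. Likewise $vG\simeq G$ is a maximal Cohen--Macaulay module, so $B/vG$ is Cohen--Macaulay of codimension one. Its canonical module
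$$
(vG)^{-1}/B=(B+Bv^{-1})/B
$$
is cyclic. Thus $vG$ is a Gorenstein ideal. Finally,
$$
uI_1/vG\simeq I_1/sG\simeq I/(s)\neq0 .
$$
Proposition~\ref{double}(a) links $I$ evenly to $uI_1$, and Proposition~\ref{double}(b) links $uI_1$ evenly to $I_1$. \QED

\begin{Theorem}\label{roof}
Let $I$, $I'$ be unmixed ideals of height $c$. Suppose that a module $V$ maps onto $R/I$ and onto $R/I'$, and that both kernels are G-filtered and admissible. Then $I$ and $I'$ are evenly linked.
\end{Theorem}
\demo
Choose a regular sequence $f_1,\ldots,f_{c-2},g,h$ in $\Ann V$ and set $S=R/(f_1,\ldots,f_{c-2})$. Choose generators $e_0,\ldots,e_n$ of $V$, with $n\geq1$, such that $e_0$ maps to $1\in R/I$ and $e_n$ maps to $1\in R/I'$. Since $g,h$ is a regular sequence that kills $V$, the rule $g^ih^{n-i}\mapsto e_i$ defines a surjection $(g,h)^nS\to V$.

For a quotient $N$ of $V$, let $I_N\subset R$ be the preimage of the kernel of $(g,h)^nS\to N$. There is an exact sequence
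\begin{equation}\label{ladder}
0\to N\longrightarrow R/I_N\longrightarrow S/(g,h)^n\to0 ,
\end{equation}
whose last term is CI-filtered. So $N\subset R/I_N$ is admissible, and $I_N$ is unmixed of height $c$ if all associated primes of $N$ have height $c$. By symmetry it suffices to link $I$ evenly to $I_V$. We do this by way of $I_M$, where $M=R/I$.

For $0\leq k\leq n$ let $\fa_k\subset S$ be the kernel of the map $(g,h)^k\to M$ sending $g^ih^{k-i}$ to the image of $e_i$. These ideals are unmixed of height two, $\fa_0=IS$, and $\fa_n=I_MS$. Given $k\geq1$, let $r\in R$ represent the image of $e_k$, and put $w=g^k-rh^k$. Then $w,h$ is a regular sequence, $w\in\fa_{k-1}\cap\fa_k$, and $(g,h)^k=h(g,h)^{k-1}+(w)$. It follows that
$$
\fa_k=h\fa_{k-1}+(w).
$$
Hence $\fa_k/(w)\simeq\fa_{k-1}/(w)$, and $I$ is evenly linked to $I_M$ by Proposition~\ref{double}(b).

Now let $0=P_0\subset\cdots\subset P_t=P$ be a G-filtration of the kernel of $V\to M$. The ideals $I_{V/P_i}$ form an ascending chain of unmixed ideals from $I_V$ to $I_M$, with successive quotients $P_{i+1}/P_i$. An element of $(P_{i+1}/P_i)^\vee\subset P_{i+1}^\vee$ lifts to $P^\vee$ and then to $V^\vee$. The lift restricts to zero on $P_i$, so it lies in $(V/P_i)^\vee$. Thus both inclusions
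$$
P_{i+1}/P_i\subset V/P_i\subset R/I_{V/P_i}
$$
are admissible, and Proposition~\ref{step} applies to each step of the chain. \QED

\begin{Remark}\label{realize}{\rm
The construction of (\ref{ladder}) can be applied to any $M\in\C$. It gives a Cohen--Macaulay ideal $I$ of height $c$ with $[R/I]=[M]$ in $L^c(R)$, and $I$ is perfect if and only if $M$ is.}
\end{Remark}

\section{The even linkage classes}
In this section we prove that, for $c\geq3$, every module in $\C$ is a direct summand of a G-filtered module. We then deduce the classification. Perfect modules are the easier case, since complete intersections suffice for them.

\begin{Proposition}\label{perfect}
A perfect module $M$ of any codimension $p$ is a direct summand of a module filtered by complete intersections of codimension $p$.
\end{Proposition}
\demo
If $p=0$ then $M$ is free. Otherwise let $B$ be the quotient of $R$ by a regular sequence of length $p-1$ in $\Ann M$. Take an exact sequence $0\to N\stackrel{\varphi}{\to}F\to M\to0$ with $F$ free over $B$. Then $N$ is perfect of codimension $p-1$, so by induction some $N\oplus N'$ is filtered by complete intersections.

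Choose $g\in\Ann M$ regular on $B$ and on all factors of this filtration. Multiplication by $g$ gives $\psi\colon F\to N$ with $\varphi\psi=g$ and $\psi\varphi=g$. Consider the endomorphisms
$$
\alpha(x,y)=(gx+\varphi y,\ gy),\qquad \beta(x,y)=(x,\ y-\psi x)
$$
of $F\oplus N$. The map $\beta$ is invertible and $\beta\alpha\beta(x,y)=(\varphi y,-g\psi x)$. Hence $M$ is a direct summand of $X={\rm coker}\,\alpha$. On the other hand, the snake lemma gives
$$
0\to F/gF\longrightarrow X\longrightarrow N/gN\to0 ,
$$
so $X\oplus N'/gN'$ has the required filtration. \QED

The hypothesis $c\geq3$ enters through the following device for reducing the number of generators.

\begin{Proposition}\label{cyclic}
Let $c\geq3$, and let $F\neq0$ be a module whose associated primes have height $c-1$. Let $N\subset F$ be a Cohen--Macaulay submodule containing an element $e_0$ with $F/Re_0\in\M^c$. Then there are complete intersections $\fb_1,\ldots,\fb_r$ of height $c-1$ and a cyclic Cohen--Macaulay submodule
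$$
Y\subset \widetilde F=F\oplus R/\fb_1\oplus\cdots\oplus R/\fb_r
$$
with $\widetilde F/Y\in\M^c$. If $F$ is a direct sum of complete intersections, then $F/N$ embeds in $\widetilde F/Y$ with CI-filtered cokernel.
\end{Proposition}
\demo
Let $e_0,\ldots,e_r$ generate $N$. We use induction on $r$, taking $Y=N$ if $r=0$. Let $r\geq1$ and choose a regular sequence ${\bf f}$ of length $c-3$ in $\Ann F$. The ideal $\m(Re_0\colon e_1)$ has height at least $c$, so it contains an element $g$ regular on $F$ and on $R/({\bf f})$. Write $ge_1=he_0$ with $h\in\m$. After adding an element of $\Ann F$ to $h$, we may assume that $\fb=({\bf f},g,h)$ has height $c-1$. Set
$$
F'=F\oplus R/\fb,\qquad e_0'=(e_0,1),\qquad N'=gN+Re_0' .
$$

Since $\fb e_0\subset gN$, we have $N'\cap F=gN$ and $N'/gN\simeq R/\fb$. Hence $N'$ is Cohen--Macaulay and $F'/N'\simeq F/gN$. This gives an exact sequence
$$
0\to F/N\stackrel{g}{\longrightarrow}F'/N'\longrightarrow F/gF\to0 .
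$$
The modules $F$ and $R/\fb$ have no common associated prime, because $g\in\fb$. Therefore $F'/Re_0'\in\M^c$. Finally $ge_0=ge_0'$ and $ge_1=he_0'$, so $N'$ is generated by $e_0',ge_2,\ldots,ge_r$. The induction hypothesis applies to $N'\subset F'$. \QED

\begin{Theorem}\label{dense}
Let $c\geq3$ and $M\in\C$. Then
\begin{itemize}
\item[{\rm (a)}] $[M]+[M^\vee]\in\Gamma$;
\item[{\rm (b)}] $M$ is a direct summand of a G-filtered module.
\end{itemize}
\end{Theorem}
\demo
We may assume $M\neq0$. For each generator of $M$ choose a complete intersection of height $c-1$ in $\Ann M$, in such a way that no two of them share a minimal prime. The sum of the corresponding quotients of $R$ maps onto $M$ with Cohen--Macaulay kernel. Apply Proposition~\ref{cyclic} with $e_0=(w,\ldots,w)$, where $w\in\Ann M$ is regular on this sum. We obtain
$$
0\to Y\longrightarrow F\longrightarrow C\to0 ,
$$
where $F$ is a direct sum of complete intersections of codimension $c-1$, $Y$ is cyclic and Cohen--Macaulay, and $C$ contains $M$ with CI-filtered quotient.

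Regard $Y$ as a quotient ring of $R$, with canonical module $\omega=\Ext^{c-1}_R(Y,R)$. Dualize the sequence and identify $\Ext_R^{c-1}(F,R)$ with $F$. This yields
$$
Y\subset F\subset\omega,\qquad \omega/F\simeq C^\vee .
$$
Choose $y\in\m\Ann(\omega/Y)$ regular on $F$. Then $y\omega$ and $y^2\omega$ are proper canonical ideals of $Y$. Hence $Y/y\omega$ and $Y/y^2\omega$ are Gorenstein rings of codimension $c$ \cite[Proposition 3.3.18]{BH}.

(a) The chain $yF\subset y\omega\subset Y\subset F$ gives
$$
[F/yF]=[C^\vee]+[Y/y\omega]+[C].
$$
Modulo $\Gamma$ this reads $0=[M^\vee]+[M]$.

(b) Let $\mathcal W$ be the class of direct summands of G-filtered modules. It is closed under extensions, as one sees by adding complements to the outer terms. By Proposition~\ref{perfect} it contains the perfect modules in $\C$.

We first show that $A=Y/y^2F$ is in $\mathcal W$. There are surjections $A\to Y/y^2\omega\to Y/yF$. Let $W$ be the fibre product of $A$ and $Y/y^2\omega$ over $Y/yF$. The projection $W\to A$ has a section. The other projection gives
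$$
0\to F/yF\longrightarrow W\longrightarrow Y/y^2\omega\to0 ,
$$
so $W$ is G-filtered and $A\in\mathcal W$.

Now $A$ is the kernel of $F/y^2F\to C$. The preimage $P$ of $M$ in $F/y^2F$ is perfect, because $C/M$ is. We have thus shown that every $M\in\C$ fits in an exact sequence
\begin{equation}\label{cover}
0\to A\longrightarrow P\longrightarrow M\to0,\qquad A\in\mathcal W,\quad P\in\C\mbox{ perfect}.
\end{equation}

Let $T$ be a complete intersection of codimension $c$ over which $M$ is a module. As $T$ is Gorenstein, there is an exact sequence $0\to M\to T^n\to M_1\to0$ with $M_1\in\C$. Take (\ref{cover}) for $M_1$, and let $X$ be the fibre product of $T^n$ and $P$ over $M_1$. Then
$$
0\to A\to X\to T^n\to0\qquad\mbox{and}\qquad 0\to M\to X\to P\to0
$$
are exact, and the first sequence shows that $X\in\mathcal W$. Choose a complete intersection $T'$ of codimension $c$ over which $X$ is a module, and a surjection $T'^{\,q}\to P$. Its kernel $P'$ is perfect. Lifting the surjection to $X$ gives
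$$
0\to P'\longrightarrow M\oplus T'^{\,q}\longrightarrow X\to0 .
$$
Hence $M\in\mathcal W$. \QED

The next argument is the one used by Thomason \cite{Th} to classify dense subcategories.

\begin{Corollary}\label{stable}
Let $c\geq3$ and $M\in\C$. If $[M]\in\Gamma$, then $M\oplus X$ is G-filtered for some G-filtered module $X$.
\end{Corollary}
\demo
Call $M,M'\in\C$ equivalent if $M\oplus X\simeq M'\oplus X'$ with $X$, $X'$ G-filtered. By Theorem~\ref{dense}(b), the equivalence classes form a group $H$ under direct sum. Suppose that $0\to A\to B\to C\to0$ is exact in $\C$ and that $A\oplus A'$ and $C\oplus C'$ are G-filtered. Then $B\oplus A'\oplus C'$ is G-filtered, so $[B]=[A]+[C]$ in $H$.

The category $\C$ is closed under extensions and kernels of surjections. Every module in $\M^c$ has a finite resolution by members of $\C$, obtained by taking syzygies over a complete intersection. So $K_0(\C)=K^c$ by the resolution theorem \cite[\S4]{Q}. We obtain a homomorphism $K^c\to H$ that kills $\Gamma$, and the assertion follows. \QED

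\begin{Theorem}\label{main}
Let $R$ be a Gorenstein local ring and let $I$, $I'$ be unmixed ideals of height $c\geq3$. Then $I$ and $I'$ are evenly linked if and only if $D(R/I)\simeq D(R/I')$ and $[R/I]=[R/I']$ in $L^c(R)$.
\end{Theorem}
\demo
Suppose that $I$ and $I'$ are directly linked to $K$ by $G$ and $G'$. Then $I/G\simeq(R/K)^\vee\simeq I'/G'$, so the two classes in $L^c(R)$ agree. The pushout $V$ of $R/G\leftarrow(R/K)^\vee\to R/G'$ contains $R/G'$ and $R/G$, with quotients $R/I$ and $R/I'$. These inclusions are admissible. Indeed, $V^\vee$ is the fibre product of $R/G$ and $R/G'$ over $(R/K)^{\vee\vee}$, and both have image $R/K$ there. Hence $D(R/I)\simeq D(V)\simeq D(R/I')$.

\medskip

For the converse set $M=R/I$ and $M'=R/I'$. It is enough to find a module $V$ that maps onto $M$ and $M'$ with admissible kernels $P,P'\in\C$. Indeed, then $[P]=[P']$ in $L^c(R)$. By Theorem~\ref{dense}(b) there is $X\in\C$ with $P\oplus X$ G-filtered, and so $[P'\oplus X]\in\Gamma$. By Corollary~\ref{stable} we can add a G-filtered module to $X$ so that $P'\oplus X$ is G-filtered too. Theorem~\ref{roof} then applies to $V\oplus X$.

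If $M$ and $M'$ are Cohen--Macaulay we take $V=M\oplus M'$. In general we proceed in three steps.

\medskip

{\em Step 1.} Let $f_1,\ldots,f_c$ be a regular sequence in $I\cap I'$, and set $T_j=R/(f_1^j,\ldots,f_c^j)$. We claim that, for $T=T_j$ with $j$ large,
\begin{equation}\label{descent}
\tau_{>0}\RHom_T(M,T)\simeq\tau_{>0}\RHom_T(M',T)
\end{equation}
in the derived category of $T$.

Let $E$ be the minimal injective resolution of $R$. For every $j$, the complex $\Hom_R(T_j,E)[c]$ is an injective resolution of $T_j$ over itself. So, up to a shift, the two sides of (\ref{descent}) are the complexes of $T_1$-modules $\tau_{>c}\Hom_R(M,E)$ and $\tau_{>c}\Hom_R(M',E)$. Replace these by quasi-isomorphic bounded complexes $U$, $U'$ of finite $T_1$-modules.

By hypothesis there are $R$-linear quasi-isomorphisms $U\to E'\leftarrow U'$, where $E'$ is a bounded below complex of $(f_1,\ldots,f_c)$-torsion injective modules. The two images lie in a bounded subcomplex $E''$ of finite modules that is quasi-isomorphic to $E'$. To get $E''$, adjoin cocycles generating the cohomology, and then kill the superfluous classes from the top degree downwards. For large $j$, $E''$ is a complex of $T_j$-modules. This proves the claim.

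\medskip

{\em Step 2.} By Auslander and Buchweitz \cite{AB} there is an exact sequence of $T$-modules
$$
0\to M\longrightarrow Y\longrightarrow C\to0
$$
with ${\rm pd}_TY<\infty$ and $C\in\C$. Take a similar sequence for $M'$. Since $\Ext^i_T(C,T)=0$ for $i>0$, (\ref{descent}) also holds for $Y$ and $Y'$.

Dualize a finite free resolution of $Y$, and continue the result to the left by a free resolution of $\Hom_T(Y,T)$. This gives a bounded above complex of finite free modules representing $\tau_{>0}\RHom_T(Y,T)$. The module $Y$ is the cokernel of the transpose of its differential from degree $0$ to degree $1$. The complexes obtained from $Y$ and $Y'$ are homotopy equivalent, so they differ only by split exact summands. Hence $Y$ and $Y'$ are isomorphic up to free summands. After adding free modules to $Y,C$ and to $Y',C'$, we may assume $Y=Y'$.

\medskip

{\em Step 3.} Choose a surjection $\pi\colon T^n\to Y$ and set
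$$
V=\{(x,x',l)\in M\oplus M'\oplus T^n \mid x-x'=\pi(l)\}.
$$
The projection $V\to M$ is onto. Its kernel $P$ is carried isomorphically to $\pi^{-1}(M')$ by the projection $V\to T^n$. Since $T^n/\pi^{-1}(M')\simeq C'$, we have $P\in\C$, and $(T^n)^\vee\to P^\vee$ is onto. This map factors through $V^\vee$, so $P\subset V$ is admissible. The same argument applies to $V\to M'$. \QED

\begin{Corollary}\label{group}
For $c\geq3$, the map $I\mapsto[R/I]$ is a bijection from the linkage classes of Cohen--Macaulay ideals of height $c$ onto $L^c(R)$. The glicci ideals correspond to $0$, and each linkage class is a single even class.
\end{Corollary}
\demo
If $K=G\colon I$, then $[R/K]=[R/G]-[(R/I)^\vee]$. By Theorem~\ref{dense}(a) this equals $[R/I]$ in $L^c(R)$. So the map is constant on linkage classes, and its fibres are even classes by Theorem~\ref{main}. Since $K^c=K_0(\C)$ and $-[M]=[M^\vee]$ in $L^c(R)$, every element is the class of a module in $\C$. Surjectivity follows from Remark~\ref{realize}. \QED

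\begin{Example}{\rm
The bound $c\geq3$ is needed. Let $c=2$ and let $R$ be the complete local ring of $x_1y_1+\cdots+x_4y_4=0$ over $\mathbb C$. Its nonfree indecomposable maximal Cohen--Macaulay modules have rank four \cite{Kn}. By Serre's construction a Gorenstein ideal of height two is a quotient of a maximal Cohen--Macaulay module of rank two, so it is a complete intersection. Links therefore preserve perfection.

Take a nonperfect $M\in\C$ and an exact sequence $0\to M'\to T^n\to M\to0$, with $T$ a complete intersection of codimension two. Remark~\ref{realize}, applied to $M\oplus M'$, gives a Cohen--Macaulay ideal of class $0$ that is not glicci.}
\end{Example}

\section{On the group of linkage classes}
In this section $c\geq3$. We compare $L^c(R)$ with the Chow groups of $R$, and then study the classes of perfect ideals. Recall that $\CH^p(R)$ is the free abelian group $Z^p$ on the primes of height $p$, modulo the cycles of the modules $R/(\p,y)$ with ${\rm ht}\,\p=p-1$ and $y\in\m\setminus\p$. The duality on $\C$ induces an involution of $K^c$, given by
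$$
[M]^\vee=\sum_{i\geq0}(-1)^i[\Ext_R^{c+i}(M,R)].
$$
It fixes every element of $\Gamma$.

\subsection{The Chow groups}

\begin{Theorem}\label{chow}
\begin{itemize}
\item[{\rm (a)}] $L^c(R)$ has a finite filtration whose successive factors are quotients of $\CH^c(R),\CH^{c+1}(R),\ldots$.
\item[{\rm (b)}] If $R$ is a quotient of a regular local ring, then
$$
L^c(R)_\QQ\simeq\bigoplus_{i\geq0}\CH^{c+1+2i}(R)_\QQ ,
$$
and the class of every perfect ideal of height $c$ is torsion.
\end{itemize}
\end{Theorem}
\demo
(a) Filter $L^c(R)$ by the images of the groups $K^p$, $p\geq c$. The $p$-th factor is a quotient of $Z^p$. If ${\rm ht}\,\p\geq c$, then $[R/(\p,y)]=0$ in $K^c$. So it suffices to show that $[R/(\p,y)]\in\Gamma$ when ${\rm ht}\,\p=c-1$.

Let $B$ be the quotient of $R$ by a regular sequence of length $c-1$ in $\p$. By \cite{AB} there is an exact sequence $0\to Z\to N_0\to R/\p\to0$, with $N_0$ maximal Cohen--Macaulay over $B$ and ${\rm pd}_BZ<\infty$. Over the total ring of fractions of $B$, which is self-injective, $Z$ becomes free and the sequence splits. Hence $N_0$ embeds in some $R/\p\oplus B^r$ with cokernel $X\in\M^c$.

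Choose complete intersections $\fa_1,\ldots,\fa_r\subset\Ann X$ of height $c-1$ such that no two summands of
$$
F=R/\p\oplus R/\fa_1\oplus\cdots\oplus R/\fa_r
$$
share an associated prime. Map $F$ onto $X$ using the same generators as before, and let $N$ be the kernel. For $N$, as for $N_0$, being Cohen--Macaulay means that
$$
\Ext^j_R(X,R)\longrightarrow\Ext^j_R(R/\p,R)
$$
is onto for $j=c$ and bijective for $j>c$. Therefore $N$ is Cohen--Macaulay.

Apply Proposition~\ref{cyclic} with $e_0=(w,\ldots,w)$, where $w\in\Ann X$ is regular on $F$. The resulting ring $Y\subset\widetilde F$ agrees with $\widetilde F$ at its minimal primes. So it is generically Gorenstein and has a proper canonical ideal $\omega$. Change $y$ by an element of $\p$ to make it regular on $\widetilde F$. As in \cite{KMMNP, MN2}, we compare two canonical ideals. The sequence
$$
0\to Y/\omega\stackrel{y}{\longrightarrow}Y/y\omega\longrightarrow Y/yY\to0
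$$
shows that $[Y/yY]\in\Gamma$. Since $\widetilde F/Y\in\M^c$, the snake lemma gives $[Y/yY]=[\widetilde F/y\widetilde F]$. The last module is the direct sum of $R/(\p,y)$ and complete intersections.

\medskip

(b) Write $R$ as a quotient of codimension $e$ of a regular local ring $A$. We use the singular Riemann--Roch theorem in the following form (\cite[Chapters 18 and 20]{F}, \cite{Ro}). For a closed set $Z\subset{\rm Spec}\,R$, the local Chern character of an $A$-free resolution defines an isomorphism $G_0(Z)_\QQ\to\CH_*(Z)_\QQ$, compatible with enlarging $Z$. Dualizing the resolution multiplies ${\rm ch}_j$ by $(-1)^j$.

Taking the limit over all $Z$ of codimension at least $c$, we get
\begin{equation}\label{RR}
K^c_\QQ\simeq Z^c_\QQ\oplus\CH^{c+1}(R)_\QQ\oplus\CH^{c+2}(R)_\QQ\oplus\cdots .
\end{equation}
Since $\RHom_R(M,R)\simeq\RHom_A(M,A)[e]$, the involution acts on the summand of codimension $c+i$ by $(-1)^{c+e}(-1)^{c+e+i}=(-1)^i$. By Theorem~\ref{dense}(a), $\Gamma_\QQ$ is exactly the fixed subspace. This gives the isomorphism.

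The components of codimension greater than $c$ in (\ref{RR}) depend only on the image of a class in $G_0(R)$. That image is zero for a perfect module of positive codimension. \QED

\begin{Corollary}
If $\CH^p(R)$ is finite for all $p\geq c$, then the Cohen--Macaulay ideals of height $c$ fall into finitely many linkage classes. If these groups vanish, then all such ideals are glicci. \QED
\end{Corollary}

The vanishing holds, for instance, in regular local rings containing a field \cite{Q, Pa}. Singular rings show a range of behaviour.

\begin{Example}{\rm
Let $R$ be the local ring at the vertex of the cone over a smooth complex hypersurface $X$, with hyperplane class $h$. For $p\leq\dim X$, the group $\CH^p(R)$ is a quotient of $\CH^p(X)/h\CH^{p-1}(X)$, and the two agree rationally \cite{Ku}.

For the quadric $x_1y_1+\cdots+x_ny_n=0$, the only nonzero Chow group of positive codimension is $\CH^{n-1}(R)=\mathbb Z$. It is generated by the regular quotient $R/(x_1,\ldots,x_n)$. Hence all Cohen--Macaulay ideals of height $c\geq n-1$ are glicci, whereas $L^c(R)\simeq\mathbb Z$ for $c=n-2,n-4,\ldots$.

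Suppose instead that $X$ has dimension $n\geq4$ and degree at least $n+2$. Then
$$
L^{n-1}(R)_\QQ\simeq\CH_0(X)_\QQ/h\CH_1(X)_\QQ .
$$
This space has infinite dimension. Otherwise $\CH_0(X)_\QQ$ would be supported on a proper closed subset, which is impossible since $H^0(X,\Omega^n_X)\neq0$ \cite{BS}.}
\end{Example}

\subsection{Perfect ideals}
To detect torsion classes we need an integral invariant. The localization sequence \cite[\S7]{Q} shows that $K^{c+1}\to K^c\to Z^c\to0$ is exact, and that the kernel of the first map is generated by the classes $[R/(\p,y)]$ with ${\rm ht}\,\p=c$. For $x\in K^c$, the element $x-x^\vee$ maps to zero in $Z^c$. Lifting it to $K^{c+1}$ and taking its cycle therefore defines a homomorphism
$$
\kappa\colon L^c(R)\longrightarrow\CH^{c+1}(R).
$$
For a Cohen--Macaulay ideal $I$, it measures the difference between $R/I$ and its canonical module. For $N\in\M^{c+1}$, the modules $N$ and $\Ext^{c+1}_R(N,R)$ have the same cycle in codimension $c+1$, so $\kappa([N])$ is twice that cycle.

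The cycles below are torsion classes of the kind studied by Atiyah and Hirzebruch \cite{AH}. The use of a localization sequence to produce perfect modules follows Roberts and Srinivas \cite{RS}.

\begin{Theorem}
Let $c\geq3$, and let $n\geq c+2$ be divisible by $3$. Let $R$ be the localization, at the homogeneous maximal ideal, of the tensor product of Veronese rings
$$
{\mathbb C}[x_1,\ldots,x_n]^{(3)}\otimes_{\mathbb C}{\mathbb C}[y_1,\ldots,y_n]^{(3)} .
$$
Then $R$ is a normal Gorenstein domain, and it has a perfect ideal of height $c$ that is not glicci.
\end{Theorem}
\demo
The tensor product is $S^H$, where $H=\mu_3\times\mu_3$ scales the two sets of variables of $S={\mathbb C}[x,y]$ by characters $a$ and $b$. The action has determinant one, so $R$ is normal and Gorenstein \cite[\S6.4]{BH}. The action is free outside a closed set of codimension $n$.

For a character $\chi$, let $N(i,j,\chi)$ be the localization of
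$$
\big(S/(x_1,\ldots,x_i,y_1,\ldots,y_j)\otimes\chi\big)^H .
$$
By the Koszul complex, its class in $G_0(R)$ is the image of $\chi(1-a)^i(1-b)^j$ under the additive map that sends a character $\eta$ to the class of $(S\otimes\eta)^H$. From $a^3=b^3=1$ we get
$$
a^{-1}(1-a)^c(1-b)=-3(1-a)^{c-2}(1-b)=b^{-1}(1-a)^{c-2}(1-b)^3 .
$$
Hence
$$
z=[N(c,1,a^{-1})]-[N(c-2,3,b^{-1})]
$$
vanishes in $G_0(R)$. The two modules have rank one on their supports $V_1$ and $V_2$, which have codimension $c+1$. Thus $\kappa(z)=2([V_1]-[V_2])$.

\medskip

We claim that $\kappa(z)\neq0$. Otherwise this cycle is rationally trivial on an open neighbourhood $W$ of the vertex of ${\rm Spec}\,S^H$. Let $\widetilde W$ be the preimage of $W$ in ${\rm Spec}\,S$. Since the action is free in codimension $c+1$, the group $\CH^{c+1}(W)$ is the equivariant Chow group $\CH_H^{c+1}(\widetilde W)$ \cite{EG}. Restriction to the origin maps it to
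$$
\CH^*(BH)={\mathbb Z}[\alpha,\beta]/(3\alpha,3\beta)
$$
(see \cite{To}), and sends a coordinate subspace to the top Chern class of its normal representation. The image of our cycle is $2(\alpha^c\beta-\alpha^{c-2}\beta^3)$, which is not zero. This proves the claim.

\medskip

Next we show that $z\in K^c$ is a combination of classes of perfect modules in $\C$. Let $Z$ be the union of $V_1$, $V_2$ and the singular locus, and let $U$ be its complement in ${\rm Spec}\,R$. The localization sequences of Thomason--Trobaugh \cite{TT} and Quillen \cite{Q} form a commutative diagram
$$
\begin{array}{ccccc}
K_1(U)&\longrightarrow&K_0(R\mbox{ on }Z)&\longrightarrow&K_0(R)\\
\downarrow&&\downarrow&&\downarrow\\
G_1(U)&\longrightarrow&G_0(Z)&\longrightarrow&G_0(R).
\end{array}
$$
The first vertical map is an isomorphism, since $U$ is regular. Hence $z$ is the Euler characteristic of a bounded complex $P$ of finite free modules with homology supported on $Z$.

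Let $f_1,\ldots,f_c$ be a regular sequence vanishing on $Z$, and set $T_j=R/(f_1^j,\ldots,f_c^j)$. Suppose that $P$ has more than one nonzero homology module, the lowest being $H_i(P)$. As $P$ is its own local cohomology complex with respect to $(f_1,\ldots,f_c)$, for large $j$ there is a morphism $T_j^r[i]\to P$ in the derived category that is onto on $H_i$. The homology of its cone occupies a shorter interval.

Repeating this, we find that $z$ is, up to sign and classes of complete intersections, the class of a module in $\M^c$ of finite projective dimension. A high syzygy of this module over a complete intersection of codimension $c$ is perfect. So $z$ has the asserted form.

\medskip

It follows that $\kappa([M])\neq0$ for some perfect $M\in\C$. By Remark~\ref{realize} there is a perfect ideal $I$ of height $c$ with $[R/I]=[M]\neq0$ in $L^c(R)$. By Corollary~\ref{group}, $I$ is not glicci. \QED

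\end{document}
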